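\documentclass[a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand\thesection{\S\arabic{section}}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\renewcommand\thetheorem{\arabic{section}.\arabic{theorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{admissible}[theorem]{Admissible blow-ups}
\newtheorem{problem}[theorem]{Open problems}

\newcommand\cO{\mathcal O}
\newcommand\GL{\mathrm{GL}}
\newcommand\Gm{\mathbb G_m}
\newcommand\VV{\mathbb V}
\newcommand\PP{\mathbb P}
\newcommand\Aff{\mathbb A}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Proj{Proj}
\DeclareMathOperator\Sym{Sym}

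\begin{document}

\title{Enough representations after blowing up:\\ Chow's lemma for Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove Chow's lemma for algebraic stacks with affine stabilizers of arbitrary dimension. A reduced, quasi-separated algebraic stack of finite type over a noetherian ring can be blown up, along a nowhere dense centre, to the quotient of a quasi-affine scheme by $\GL_n$ if and only if its diagonal is separated and its generic stabilizers are affine. The centre can be kept away from any given open substack which is already such a quotient. Thus the birational form of Totaro's questions on the resolution property has a positive answer in every characteristic, with no assumption on the singularities and without affineness of the diagonal. The proof embeds a chart in a vector bundle by means of representative functions, and recovers the arrows of the stack from this embedding.
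\end{abstract}

\section*{Introduction}

An algebraic stack is a smooth groupoid taken up to Morita equivalence, and a vector bundle on the stack is a representation of the groupoid. The stacks one understands best are those with a large supply of representations. By theorems of Totaro and Gross \cite{To,Gr}, a stack with affine stabilizers has the \emph{resolution property} (every coherent sheaf is a quotient of a vector bundle) exactly when it has the form $[W/\GL_n]$ with $W$ a quasi-affine scheme. Such a stack is called \emph{basic}. Many stacks are not basic. There are bundles of tori over a nodal curve, and $\Gm$-gerbes over a normal surface, with no faithful representation, and the stack of prestable curves of genus zero has none either \cite{EHKV,Kr13}; see \cite[\S2.1]{AHL} for a recent survey. Totaro asked whether a stack with affine diagonal has the resolution property when it has finite stabilizers, or when it is smooth \cite[Questions 1 and 2]{To}.

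For varieties, the classical remedy for a shortage of bundles is Chow's lemma: a suitable blow-up is quasi-projective. Raynaud and Gruson extended it to algebraic spaces, with control of the centre \cite{RG}. Stacks with finite stabilizers have finite covers by schemes \cite[Theorem 2.7]{EHKV}, and separated stacks have proper covers by quasi-projective schemes \cite{Ol}. A proper cover by a scheme is impossible once an affine stabilizer of positive dimension is present. For such stacks, the results known to us are of three kinds. Some start from a quotient presentation, like Sumihiro's equivariant Chow lemma \cite{Su}. Some are local, and provide quotient presentations on strata \cite[Proposition 3.5.9]{Kr99} or on \'etale neighbourhoods \cite{AHR}. Finally, the theorem of Edidin and Rydh \cite{ER} requires a good moduli space and uses saturated blow-ups, which discard points and are not proper.

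This leaves the problem of deciding which Artin stacks can be made basic by a \emph{modification}, that is, by a proper representable morphism which is an isomorphism over a dense open substack. We solve it here. All stacks are quasi-separated and of finite type over a noetherian ring. Our results are the following.

\smallskip
\textbf{Theorem \ref{thm:chow}.} \emph{A reduced stack has a basic modification if, and only if, its diagonal is separated and the stabilizers of its generic points are affine.}

\smallskip
\textbullet\ The modification can be taken to be a blow-up, and one can prescribe where it is an isomorphism. In this form the result does not require reducedness:

\smallskip
\textbf{Theorem \ref{thm:main}.} \emph{Let $U$ be a dense open substack of a stack $X$. Some blow-up of $X$ with centre disjoint from $U$ is basic if, and only if, $U$ is basic and the diagonal of $X$ is separated.}

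\smallskip
\textbullet\ Separatedness of the diagonal is a mild condition; in \cite{LMB} it is part of the definition of an algebraic stack. For reduced stacks, both of Totaro's questions therefore have a positive answer after one blow-up, under much weaker hypotheses than his. In particular, blowing up turns a separated diagonal into an affine one. We make no claim about the questions as originally stated, without a blow-up.

\smallskip
\textbullet\ Every stack with separated diagonal and affine stabilizers is the image of a basic stack under a projective morphism (Corollary \ref{cor:envelope}). If the stack is smooth over a field of characteristic zero, blow-ups with smooth centres make it basic (Corollary \ref{cor:smooth}). A flat separated group with affine generic fibre becomes linear after a blow-up of its base (Corollary \ref{cor:groups}).

\smallskip
The proof has a parallel in Trentinaglia's duality theory for proper Lie groupoids \cite{Tr}. There, a groupoid is compared with the one reconstructed from its representations by means of \emph{representative charts}: sets of arrows which a single representation embeds, so that its matrix coefficients serve as coordinates. We borrow the name for a similar algebraic notion, show that such a chart exists after a blow-up, and reconstruct the arrows from it (\ref{sec:charts}). In \cite{Tr}, invariant objects are produced by averaging over a Haar system. Here they come from Proposition \ref{prop:invariant}, by which any blow-up of a chart is dominated, on a smaller chart, by a blow-up of the stack.

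Several ingredients are borrowed. Recognizing a quotient stack from a space embedded in a vector bundle goes back to \cite[Lemma 2.12]{EHKV}. The two devices in the proof of Proposition \ref{prop:invariant}, projectivity of smooth algebras and stratification of an \'etale morphism, are used for related purposes by Rydh \cite{Ry11,Ry16}. The flattening theorem for stacks and the relative Chow lemma (\ref{thm:flat} and \ref{cor:relchow}) have long been announced by Rydh, who treats proper morphisms in \cite{Ry25}. We do not claim these two statements, and we prove them because we know of no published proof in the generality needed.

\tableofcontents

\section{Basic stacks and admissible blow-ups}\label{sec:basic}

This section fixes the terminology and collects some standard facts. Let $\Lambda$ be a noetherian ring. A \emph{stack} is a quasi-separated algebraic stack, in the sense of \cite{SP}, of finite type over $\Lambda$. No finiteness is required of test schemes. ``Representable'' means representable by algebraic spaces. A \emph{chart} of $X$ is a smooth surjective morphism $S\to X$ from a separated scheme of finite type. Vector bundles have constant rank. For a coherent sheaf $M$ we write
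\[
\VV(M)=\Spec\Sym M,\qquad \PP(M)=\Proj\Sym M,
\]
and $\VV^*(M)$ for the complement of the zero section in $\VV(M)$. It is a $\Gm$-torsor over $\PP(M)$. Every quasi-coherent sheaf on a stack is the filtered union of its coherent subsheaves \cite[15.4]{LMB}, \cite[Tag 0GRF]{SP}.

\begin{definition}
A stack $X$ is \emph{basic} if it admits a quasi-affine morphism to $B\GL_n$ for some $n$, in other words, if some vector bundle on $X$ has a quasi-affine frame bundle. A morphism $Y\to X$ is \emph{quasi-projective} if it factors through an immersion $Y\to\PP(M)$ with $M$ coherent on $X$.
\end{definition}

We shall use the theorem of Totaro and Gross in the following form \cite[Theorem 1.1, Proposition 1.3]{To}, \cite[Theorem 1.1]{Gr}: \emph{a stack is basic if and only if it has affine stabilizers and the resolution property, and its diagonal is then affine.}

\begin{lemma}\label{lem:standard}
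\textup{(i)} A quasi-affine morphism $f:Y\to X$ factors through an immersion into $\VV(M)$ for some coherent $M$. In particular it is quasi-projective.

\textup{(ii)} If $Y$ is quasi-projective over $X$, so is every blow-up of $Y$.

\textup{(iii)} If $G$ is a product of general linear groups, then $BG$ is basic. A finite disjoint union of basic stacks is basic. A stack quasi-projective over a basic stack is basic.
\end{lemma}

\begin{proof}
In (i), take for $M$ a large coherent subsheaf of $f_*\cO_Y$, and note that $\VV(M)$ is open in $\PP(M\oplus\cO)$. In (ii), the blow-up $g:Y'\to X$ carries a relatively ample line bundle $L$, and we embed it using a large coherent subsheaf of $g_*L^{m}$ with $m\gg0$. In both cases the assertion is checked on an affine chart of $X$, where it is classical.

For (iii), embed $G$ in $\GL_N$ by diagonal blocks. The quotient $\GL_N/G$ is affine, being the scheme of complete systems of orthogonal idempotent matrices of given ranks. So $BG\to B\GL_N$ is affine. It follows that $B\GL_n\to B\GL_N$ is affine for $n\le N$, which gives the claim on disjoint unions. Finally, $\PP(M)$ is open in $[\VV(M)/\Gm]$, hence quasi-affine over $X\times B\Gm$.
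\end{proof}

\begin{admissible}\label{admissible}
Let $U\subset X$ be open. For $Y$ over $X$, write $Y_U$ for the preimage of $U$. A coherent ideal of $\cO_Y$ is \emph{$U$-admissible} if it is the unit ideal on $Y_U$. A \emph{$U$-admissible blow-up} is the blow-up of such an ideal. Blow-ups and schematic closures commute with flat base change.

A composite of $U$-admissible blow-ups is again one. Indeed, let $\pi:X'\to X$ be the blow-up of $I$ and let $J$ be a $U$-admissible ideal on $X'$. For $m\gg0$ the sheaf $K=\pi_*(J\cdot I^m\cO_{X'})$ is contained in $\pi_*(I^m\cO_{X'})=I^m$ and generates $J\cdot I^m\cO_{X'}$. The blow-up of $J$ is then the blow-up of $X$ in $IK$.

We call $(X,U)$ \emph{prepared} if $X\setminus U$ is the support of an effective Cartier divisor. Blowing up $X\setminus U$ achieves this, and further $U$-admissible blow-ups preserve it. If $(X,U)$ is prepared and $Y$ is flat over $X$, then $Y_U$ is schematically dense in $Y$. In particular, a locally principal $U$-admissible ideal on such a $Y$ is invertible.

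Let $X'\to X$ be a $U$-admissible blow-up with $(X',U)$ prepared. The \emph{strict transform} of $Y\to X$ is the schematic closure of $Y_U$ in $Y\times_XX'$. If $Y_U$ is schematically dense in $Y$, this is the blow-up of $Y$ in the inverse image of the ideal. For a coherent sheaf $M$ on $X$, we denote by $M^\sharp$ the quotient of its pullback to $X'$ by the sections which vanish over $U$.

We need the following result of Raynaud and Gruson \cite[I.5.4.2--5.4.3]{RG}, \cite[Tag 0ESN]{SP}, which can be checked on a chart.
\begin{quote}
$(*)$ \emph{Let $(X,U)$ be prepared, and let $N$ be a coherent sheaf which is locally free of rank $r$ on $U$. Then the Fitting ideal $\mathrm{Fit}_r(N)$ is $U$-admissible, and on its blow-up $N^\sharp$ is locally free of rank $r$.}
\end{quote}
\end{admissible}

\begin{lemma}\label{lem:bundles}
Let $(X,U)$ be prepared, let $M$ be coherent on $X$, and let $E_U\to M|_U$ be a surjection from a vector bundle on $U$. On some $U$-admissible blow-up of $X$, it extends to a surjection $E\to M^\sharp$ from a vector bundle. In particular (take $M=0$), every vector bundle on $U$ extends to such a blow-up.
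\end{lemma}

\begin{proof}
The inclusion $j:U\to X$ is affine, so $j_*E_U\to j_*j^*M$ is surjective. Hence the quasi-coherent sheaf $j_*E_U\times_{j_*j^*M}M$ maps onto $M$, and it restricts to $E_U$ on $U$. A large coherent subsheaf $N$ has the same two properties. Apply $(*)$ and put $E=N^\sharp$.
\end{proof}

The next lemma is well known; compare \cite[Proposition 3.5.9]{Kr99}.

\begin{lemma}\label{lem:generic}
A reduced stack whose generic points have affine stabilizers contains a dense basic open substack.
\end{lemma}

\begin{proof}
By \cite[Tag 06RC]{SP}, a dense open substack is a gerbe. Shrinking it and treating the components separately, we may assume that $X$ is a gerbe over an integral affine scheme $T$, with function field $K$. For some finite extension $L/K$ we have $X_L=BH$, where $H$ is an affine algebraic group over $L$. This stack is basic by \cite[Lemma 3.1]{To}.

The projection $\pi:X_L\to X_K$ is finite and flat. Given a coherent sheaf $M$ on $X_K$, choose a vector bundle $E$ mapping onto $\pi^*M$. Then the vector bundle $\pi_*E$ maps onto $\pi_*\pi^*M=M\otimes_KL$, and so onto $M$. Thus $X_K$ has the resolution property and is basic. As all objects are finitely presented, a quasi-affine morphism $X_K\to B\GL_{n,K}$ extends to a quasi-affine morphism over a dense open subset of $T$.
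\end{proof}

\section{Invariant blow-ups}\label{sec:invariant}

The ideals on a stack are the invariant ideals on a chart. The constructions of scheme theory, applied to a chart, produce ideals which are not invariant. The following proposition allows us to use them nevertheless.

\begin{proposition}\label{prop:invariant}
Let $(X,U)$ be prepared, let $p:S\to X$ be a chart, and let $I$ be a $U$-admissible ideal on $S$. There are a $U$-admissible blow-up $X'\to X$ and an open subscheme $S^\circ\subset S\times_XX'$ such that $S^\circ\to X'$ is a chart and $I\cO_{S^\circ}$ is invertible.
\end{proposition}

We shall factor $p$ into a morphism with connected fibres and an \'etale morphism. The two factors are handled by the next two lemmas.

\begin{lemma}\label{lem:content}
Let $q:S\to Y$ be smooth, representable and surjective, with geometrically connected fibres, and let $I\subset\cO_S$ be a coherent ideal. There is a coherent ideal $\mathfrak c\subset\cO_Y$, the \emph{content} of $I$, such that for every scheme $T$ over $Y$,
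\[
I\cO_{S\times_YT}=0\quad\Longleftrightarrow\quad \mathfrak c\,\cO_T=0 .
\]
\end{lemma}

\begin{proof}
The stated property determines $\mathfrak c$ and is stable under base change. So we may work locally in the smooth topology of $Y$, and assume $Y=\Spec A$. Choose an \'etale surjection $S_1\to S$ from an affine scheme. After a further smooth base change, $S_1\to Y$ has a section. The connected components of the fibres which meet the section form an open subscheme of $S_1$ \cite[IV.15.6.5]{EGA}, and its fibres are geometrically integral. Taking an affine open subset of it and shrinking $Y$, we obtain an \'etale morphism $\Spec B\to S$, where $B$ is a smooth $A$-algebra with geometrically integral fibres. Such an algebra is a projective $A$-module \cite[I.3.3.1]{RG}.

The image of $\Spec B$ is open and dense in every fibre of $q$. These fibres are geometrically integral, so the image remains schematically dense after any base change \cite[IV.11.10.10]{EGA}. Hence, for an $A$-algebra $A'$, the ideal $I$ vanishes on $S_{A'}$ if and only if $IB$ maps to zero in $B\otimes_AA'$. Since $B$ is a direct summand of a free module, this holds if and only if all the elements $\ell(f)$, with $f\in IB$ and $\ell\in\mathrm{Hom}_A(B,A)$, vanish in $A'$. Let $\mathfrak c$ be the ideal they generate.
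\end{proof}

\begin{lemma}\label{lem:etale}
Let $(X,U)$ be prepared, let $e:Y\to X$ be \'etale and representable (not necessarily separated), and let $I$ be a $U$-admissible ideal on $Y$. There is a $U$-admissible blow-up $X'\to X$ such that $I$ becomes invertible on $Y\times_XX'$.
\end{lemma}

\begin{proof}
Every reduced closed substack of $X$ has a dense open substack over which $e$ is finite. On a chart this is the generic finiteness of quasi-finite, quasi-separated morphisms, and finiteness descends to the image of an open subset of the chart. By noetherian induction there are open substacks
\[
\varnothing=X^0\subset X^1\subset\dots\subset X^m=X
\]
such that $e$ is finite over each $(X^k\setminus X^{k-1})_{\mathrm{red}}$. Finiteness of $e$ is not affected by nilpotent thickenings of the base. So $e$ becomes finite over every stack which maps into one of the sets $X^k\setminus X^{k-1}$. This property of the filtration is inherited by its preimage on any blow-up.

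Keeping $m$ fixed, we show by descending induction on $k$ that the lemma holds, for all such data, whenever $I$ is the unit ideal over $X^k$. For $k=m$ there is nothing to prove, and $k=0$ is the general case. Assume the assertion for $k$, and let $I$ be the unit ideal over $X^{k-1}$.

We first form the product of the conjugates of $I$ over $X^k$. Let $\mathfrak a\subset\cO_{X^k}$ be the ideal of the reduced closed substack $Z=X^k\setminus(X^{k-1}\cup U)$. Over $X^k$, the ideal $I$ contains $\mathfrak a^n\cO_Y$ for some $n\geq1$. Let $d\ge1$ bound the number of points in the geometric fibres of $e$, and let $Z'$ be the closed substack defined by $\mathfrak a^{nd}$. Over $Z'$ the morphism $e$ is finite \'etale. Locally in the smooth topology of $Z'$, it is a disjoint union of copies of the base, and $I$ induces an ideal on each copy. The product of these ideals does not depend on their order, so it descends to an ideal of $\cO_{Z'}$. Let $J\subset\cO_{X^k}$ be its preimage. As $J\supset\mathfrak a^{nd}$, we can extend $J$ by the unit ideal on $U$, and then to a coherent ideal on $X$.

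Let $A$ be the strict henselization of a chart of $X$ at a point over $Z$. Each of the $d'\le d$ points of the corresponding geometric fibre of $e$ determines a lift $\Spec A\to Y$, and hence an ideal $I_i\subset A$ generated by $I$. Every $I_i$ contains $\mathfrak a^nA$. Therefore
\begin{equation}\label{eq:norm}
JA=I_1\cdots I_{d'}+\mathfrak a^{nd}A=I_1\cdots I_{d'} .
\end{equation}
Let $X_1$ be the blow-up of $J$ and put $Y_1=Y\times_XX_1$. A factor of an invertible ideal is invertible, so by \eqref{eq:norm} each $I_i$ becomes invertible on $\Spec A\times_XX_1$. The lifts $\Spec A\to Y$ are flat and reach every point over $Z$. Thus $I'=I\cO_{Y_1}$ is invertible at all points over $Z$, and hence over $X^k\cup U$.

It follows that $F=\mathrm{Fit}_1(I')$ is a $U$-admissible ideal on $Y_1$ which is the unit ideal over $X^k$. By induction there is a $U$-admissible blow-up $X'\to X_1$ such that $F$ becomes invertible on $Y'=Y\times_XX'$. Then $Y'\to Y_1$ factors through the blow-up $Y_2$ of $F$. By $(*)$, the sheaf $(I')^\sharp$ on $Y_2$ is a line bundle, and it maps onto $I\cO_{Y_2}$. So $I\cO_{Y'}$ is locally principal, and by \ref{admissible} it is invertible.
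\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:invariant}]
For a smooth morphism of finite presentation, the connected components of the geometric fibres are parametrized by an \'etale algebraic space over the base, whose formation commutes with base change \cite[6.8]{LMB}, \cite[Th\'eor\`eme 2.5.2]{Ro}. By descent we obtain a factorization
\[
S\xrightarrow{\ q\ }Y\xrightarrow{\ e\ }X
\]
of $p$, with $q$ as in Lemma \ref{lem:content} and $e$ as in Lemma \ref{lem:etale}. The content $\mathfrak c$ of $I$ is $U$-admissible because $q$ is surjective. Choose $X'$ so that $\mathfrak c$ becomes invertible on $Y'=Y\times_XX'$. The stack $S'=S\times_XX'$ is a blow-up of $S$, hence a separated scheme.

Since $I$ vanishes over the zero locus of $\mathfrak c$, and $\mathfrak c\cO_{S'}$ is invertible, we have $I\cO_{S'}=\mathfrak c\cdot I'$ for an ideal $I'$. Let $S^\circ$ be the complement of the zero locus of $I'$. Then $I\cO_{S^\circ}$ is invertible, and it suffices to show that $S^\circ\to Y'$ is surjective.

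Suppose that it misses a point. Let $(A,\mathfrak m)$ be the local ring of a chart of $Y'$ at a point above it, and write $\mathfrak cA=\gamma A$, where $\gamma$ is not a zero divisor. The closed fibre of $S'_A\to\Spec A$ is reduced, so $I'$ vanishes on it. Hence $I$ vanishes on $S'_{A/\gamma\mathfrak m}$. By Lemma \ref{lem:content} we get $\gamma\in\gamma\mathfrak m$, which is impossible.
\end{proof}

\subsection*{Flattening}

The theorem of Raynaud and Gruson \cite[I.5.2.2, I.5.7.9]{RG}, \cite[Tag 087A]{SP} is the case of the next statement in which $X$ is a scheme.

\begin{theorem}\label{thm:flat}
Let $f:Y\to X$ be a representable morphism which is flat over an open substack $U\subset X$. There is a $U$-admissible blow-up $X'\to X$, with $(X',U)$ prepared, such that the strict transform $Y'\to X'$ is flat. If $f$ is separated and an isomorphism over $U$, then $Y'\to X'$ is an open immersion.
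\end{theorem}

\begin{proof}
We may assume $(X,U)$ prepared. Let $S\to X$ be an affine chart. By the theorem for schemes, there is a $U$-admissible ideal $I$ on $S$, with blow-up $S''$, such that the strict transform $Y''$ of $Y\times_XS$ is flat over $S''$. Take $X'$ and $S^\circ$ as in Proposition \ref{prop:invariant}. Then $S^\circ\to S$ factors through $S''$.

The closed subspace $Y''\times_{S''}S^\circ$ of $Y\times_XS^\circ$ is flat over $S^\circ$. It is therefore the schematic closure of its part over $U$, which means that it equals $Y'\times_{X'}S^\circ$. Since $S^\circ$ is a chart of $X'$, the morphism $Y'\to X'$ is flat.

Under the additional hypotheses, the diagonal of $Y'\to X'$ is a closed immersion and an isomorphism over $U$. Its target $Y'\times_{X'}Y'$ is flat over $X'$, so the diagonal is an isomorphism. A flat monomorphism of finite presentation is an open immersion.
\end{proof}

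The relative form of Chow's lemma now follows as in \cite[I.5.7.14]{RG}.

\begin{corollary}\label{cor:relchow}
Let $Y\to X$ be representable and separated, and let $W\subset Y$ be an open substack which is quasi-projective over $X$. Then some $W$-admissible blow-up of $Y$ is quasi-projective over $X$.
\end{corollary}

\begin{proof}
Choose an immersion $W\to\PP(M)$ and let $P$ be its schematic image, so that $W$ is open in $P$. Let $\Gamma$ be the schematic closure of $W$ in $Y\times_XP$. As $P$ and $Y$ are separated over $X$, the substack $W$ is closed both in $W\times_XP$ and in $Y\times_XW$. So both projections $\Gamma\to Y$ and $\Gamma\to P$ are isomorphisms over $W$.

Apply Theorem \ref{thm:flat} to $\Gamma\to Y$. We get a $W$-admissible blow-up $Y_1\to Y$, with $W$ schematically dense in $Y_1$, over which the strict transform of $\Gamma$ is an open immersion. This open immersion is proper and has dense image, so it is an isomorphism. We thus obtain a representable, separated morphism $Y_1\to\Gamma\to P$, which is an isomorphism over $W$.

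Now apply Theorem \ref{thm:flat} to $Y_1\to P$. The strict transform of $Y_1$ is a $W$-admissible blow-up of $Y_1$, and it is open in a blow-up of $P$. We conclude by Lemma \ref{lem:standard}(ii).
\end{proof}

\section{Representative charts}\label{sec:charts}

We should like to apply Corollary \ref{cor:relchow} to a morphism $X\to BG$, with $G$ a product of general linear groups. For this the morphism must be representable and separated. In other words, we need representations which distinguish the arrows of the groupoid, and which also detect whether a family of arrows has a limit. The following notion provides both.

\begin{definition}\label{def:chart}
A \emph{representative chart} of $X$ consists of a chart $p:C\to X$, two vector bundles $E_1,E_2$ on $X$, and a closed immersion over $X$
\[
C\hookrightarrow\VV^*(E_1)\times_X\VV(E_2).
\]
\end{definition}

\begin{remark}
The groupoid $R=C\times_XC$, with source $s$ and target $t$, has a representation $\varrho$ on the pullback $F$ of $\VV(E_1\oplus E_2)$ to $C$. The immersion in Definition \ref{def:chart} amounts to a section $\zeta$ of $F$, and its base change along $p$ is the map
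\[
R\longrightarrow F,\qquad g\mapsto\varrho(g)\cdot\zeta(s(g)).
\]
Thus the arrows are embedded by their target together with finitely many matrix coefficients. These coefficients are the representative functions of \cite[\S1]{Tr}, and our definition resembles \cite[Definition 3.3]{Tr}. The requirement that the immersion be closed does the work done there by properness.
\end{remark}

\begin{theorem}\label{thm:charts}
Let $X$ be a stack with separated diagonal, and let $U\subset X$ be a basic open substack. Then some $U$-admissible blow-up of $X$ has a representative chart.
\end{theorem}

\begin{proof}
The hypotheses are inherited by $U$-admissible blow-ups, so we may assume $(X,U)$ prepared. We first look for a chart which is quasi-affine over the stack.

Let $S\to X$ be a chart with $S$ affine. This morphism is the composite of its graph $S\to S\times X$, which is a base change of the diagonal of $X$, and of the projection to $X$. Hence it is separated. In the same way $S_U\to U$ is quasi-affine, because $U$ has affine diagonal and $S_U$ is a quasi-affine scheme. So $S_U$ is quasi-projective over $X$, by Lemma \ref{lem:standard}(i). Corollary \ref{cor:relchow} yields a $U$-admissible ideal $I$ on $S$ whose blow-up $S''$ is quasi-projective over $X$.

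The scheme $S''$ need not be smooth, or even flat, over $X$. To repair this, apply Proposition \ref{prop:invariant} to $I$, obtaining $X'$ and $S^\circ\subset S\times_XX'$. The morphism $S^\circ\to S$ lifts to $S''$. The resulting map $S^\circ\to S''\times_XX'$ is a section, over the open subscheme $S^\circ$, of the separated morphism $S''\times_XX'\to S\times_XX'$. So it is an immersion, and the chart $S^\circ$ admits an immersion into $\PP(M)$ for some coherent sheaf $M$ on $X'$. Let $C$ be the preimage of $S^\circ$ in $\VV^*(M)$. It is a $\Gm$-torsor over $S^\circ$, hence a chart of $X'$. From now on we write $X$ for $X'$.

Let $\Spec\mathcal A$ be the schematic closure of $C$ in $\VV(M)$. The complement of $C$ in $\Spec\mathcal A$ is closed. Choose a coherent $\cO_X$-submodule $M_1\subset\mathcal A$ which generates its ideal, and put $M_2=M$. Then $\Spec\mathcal A$ is closed in $\VV(M_1)\times_X\VV(M_2)$, and $C$ is its intersection with $\VV^*(M_1)\times_X\VV(M_2)$. We have obtained a closed immersion
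\[
C\hookrightarrow\VV^*(M_1)\times_X\VV(M_2).
\]

It remains to replace the $M_i$ by vector bundles. Since $U$ has the resolution property, Lemma \ref{lem:bundles} provides a $U$-admissible blow-up $X''\to X$ and surjections $E_i\to M_i^\sharp$ from vector bundles on $X''$. In the chart $C''=C\times_XX''$, the part over $U$ is schematically dense. Hence the base change of the above immersion factors through the closed substack $\VV^*(M_1^\sharp)\times_{X''}\VV(M_2^\sharp)$. The latter is closed in $\VV^*(E_1)\times_{X''}\VV(E_2)$.
\end{proof}

We come to the reconstruction of the arrows.

\begin{proposition}\label{prop:reconstruct}
Let $(C,E_1,E_2)$ be a representative chart of $X$, and let $Y$ be the fibre product over $X$ of the frame bundles of $E_1$ and $E_2$. Then $Y$ is a separated algebraic space.
\end{proposition}

\begin{proof}
Let $a$ and $b$ be the ranks, and put $Q=(\Aff^a\setminus0)\times\Aff^b$. An object $y$ of $Y(T)$ consists of an object $x$ of $X(T)$ and of frames of $x^*E_1$ and $x^*E_2$. The points of $Z_y=C\times_{X,x}T$ over a $T$-scheme are the pairs $(c,\varphi)$, where $c$ is a point of $C$ and $\varphi:p(c)\to x$ is an isomorphism. By means of the frames, $Z_y$ is a closed subscheme of $Q\times T$, and it is smooth and surjective over $T$. It carries a tautological pair
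\[
c_y:Z_y\to C,\qquad \varphi_y:p(c_y)\to x|_{Z_y}.
\]

Let $\theta:y_1\to y_2$ be an isomorphism, that is, an isomorphism $x_1\to x_2$ which respects the frames. The map $(c,\varphi)\mapsto(c,\theta\varphi)$ is an isomorphism $Z_{y_1}\to Z_{y_2}$ which commutes with the two embeddings into $Q\times T$. So $Z_{y_1}$ and $Z_{y_2}$ are one and the same subscheme $Z$, we have $c_{y_1}=c_{y_2}$, and
\begin{equation}\label{eq:arrow}
\theta|_Z=\varphi_{y_2}\circ\varphi_{y_1}^{-1}.
\end{equation}
Since $Z\to T$ is a smooth cover, \eqref{eq:arrow} shows that there is at most one such $\theta$. Hence $Y$ is an algebraic space \cite[Tag 04SZ]{SP}.

As $Y$ is quasi-separated, we may test separatedness by the valuative criterion. Let $T$ be the spectrum of a valuation ring with fraction field $K$, and let $y_1,y_2\in Y(T)$ be isomorphic over $K$. The closed subschemes $Z_{y_1}$ and $Z_{y_2}$ of $Q\times T$ are flat over $T$, and by the preceding paragraph they have the same generic fibre. So they coincide; call this subscheme $Z$. The maps $c_{y_1},c_{y_2}:Z\to C$ agree on the schematically dense generic fibre $Z_K$. Since $C$ is separated, they are equal.

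Consequently $\varphi_{y_2}\circ\varphi_{y_1}^{-1}$ is defined, and is an isomorphism $x_1|_Z\to x_2|_Z$. By \eqref{eq:arrow} it respects the frames over $Z_K$, and therefore over $Z$. Thus the two morphisms $y_1,y_2:T\to Y$ agree on the cover $Z$ of $T$, and they are equal.
\end{proof}

\section{Main criterion for the existence of a basic model}\label{sec:main}

We now assemble the preceding results. One more lemma is needed, to show that a modification cannot cure a non-separated diagonal.

\begin{lemma}\label{lem:necessary}
Let $X'\to X$ be proper, representable, and an isomorphism over a dense open substack $U$. If $X'$ has separated diagonal, so has $X$.
\end{lemma}

\begin{proof}
Let $T$ be the spectrum of a valuation ring with fraction field $K$. Let $x\in X(T)$ send the generic point into $U$, and let $g$ be an automorphism of $x$ which is trivial over $K$. We claim that $g$ is trivial. The proper algebraic space $X'\times_XT$ over $T$ has generic fibre $\Spec K$, so it has exactly one section \cite[Tag 0A40]{SP}. The action of $g$ on this space must fix the section. Thus $g$ lifts to an automorphism $g'$ of the corresponding object of $X'(T)$. Over $K$ the lift is trivial, because $X'_U=U$. Since $X'$ has separated diagonal, $g'$ is trivial, and the claim follows.

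Let $S$ be a chart of $X$ and let $H\to S$ be the pullback of the inertia stack. The diagonal of $X$ is separated if and only if the unit section $S\to H$ is a closed immersion. Choose an \'etale surjection $H_1\to H$ from an affine scheme, and put $S_1=S\times_HH_1$. Then $S_1\to H_1$ is a monomorphism of finite type, so $S_1$ is a scheme, and $(S_1)_U$ is dense in it. By the claim, $S_1\to H_1$ satisfies the valuative criterion of properness for all valuations whose generic point lies in $(S_1)_U$. This suffices for properness \cite[Tag 0894]{SP}, and a proper monomorphism is a closed immersion.
\end{proof}

\begin{theorem}[Main criterion]\label{thm:main}
Let $U$ be a dense open substack of a stack $X$. The following conditions are equivalent:
\begin{enumerate}
\item[\textup{(a)}] $U$ is basic and the diagonal of $X$ is separated;
\item[\textup{(b)}] some $U$-admissible blow-up of $X$ is basic;
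\item[\textup{(c)}] there is a proper representable morphism from a basic stack to $X$ which is an isomorphism over $U$.
\end{enumerate}
The implication \textup{(a)}$\Rightarrow$\textup{(b)} holds even if $U$ is not dense.
\end{theorem}

\begin{proof}
(Necessity.) Clearly (b) implies (c). An open substack of a basic stack is basic, so (c) implies (a) by Lemma \ref{lem:necessary}.

(Sufficiency.) Assume (a). We may replace $X$ by $U$-admissible blow-ups finitely many times. Choose a vector bundle on $U$ whose frame bundle $W$ is quasi-affine. By Lemma \ref{lem:bundles} we may assume that it extends to a vector bundle $E_0$ on $X$. By Theorem \ref{thm:charts} we may also assume that $X$ has a representative chart $(C,E_1,E_2)$.

The bundles $E_0,E_1,E_2$ define a morphism $X\to BG$, where $G$ is a product of three general linear groups. Let $Y\to X$ be the corresponding $G$-torsor. It is affine over the space of Proposition \ref{prop:reconstruct}, so it is a separated algebraic space. This means that $X\to BG$ is representable and separated. Moreover $Y_U$ is affine over $W$, so $U\to BG$ is quasi-affine, and hence quasi-projective. By Corollary \ref{cor:relchow}, some $U$-admissible blow-up of $X$ is quasi-projective over $BG$. It is basic by Lemma \ref{lem:standard}(iii).
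\end{proof}

Combining this with Lemma \ref{lem:generic}, and recalling that basic stacks have affine stabilizers, we obtain:

\begin{theorem}[Chow's lemma]\label{thm:chow}
A reduced stack has a basic modification if, and only if, its diagonal is separated and the stabilizers of its generic points are affine. The modification can then be taken to be a blow-up with nowhere dense centre.\qed
\end{theorem}

\subsection*{Applications}

\begin{corollary}\label{cor:envelope}
Let $X$ be a stack with separated diagonal whose generic points have affine stabilizers.
\begin{enumerate}
\item[\textup{(i)}] All stabilizers of $X$ are affine.
\item[\textup{(ii)}] There is a projective surjective morphism from a basic stack to $X$, which has a section over each member of a finite partition of $X$ into reduced locally closed substacks.
\item[\textup{(iii)}] If $X$ is normal, it has the resolution property outside a closed substack of codimension at least two.
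\end{enumerate}
\end{corollary}

\begin{proof}
We may assume $X$ reduced. Let $X'\to X$ be a basic blow-up, along an ideal $I$ which is the unit ideal on a dense open substack $U$.

(i) Let $G_x$ be the stabilizer of a geometric point $x$. The fibre of $X'$ over $x$ is a nonempty closed subscheme of $\PP(x^*I)$. The kernel of $G_x\to\GL(x^*I)$ acts trivially on it, so this kernel is a closed subgroup of a stabilizer of $X'$, and is affine. Thus $G_x$ is an extension of affine groups.

(ii) By (i) and noetherian induction, the assertion holds for $(X\setminus U)_{\mathrm{red}}$. Take the disjoint union of $X'$ with the basic stack so obtained.

(iii) The ideal $I$ is invertible outside a closed substack of codimension at least two. The complement of that substack is isomorphic to an open substack of $X'$.
\end{proof}

\begin{corollary}\label{cor:smooth}
Let $X$ be smooth over a field of characteristic zero, with separated diagonal and affine generic stabilizers. A finite sequence of blow-ups with smooth, nowhere dense centres transforms $X$ into $[W/\GL_n]$ with $W$ smooth and quasi-affine.
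\end{corollary}

\begin{proof}
Let $X'$ and $I$ be as in the last proof. There is a sequence of blow-ups with smooth centres over the zero locus of $I$ which makes $I$ invertible and commutes with smooth morphisms \cite[Theorem 3.35]{Ko}. It therefore descends from a chart to $X$. Its result $X''$ is smooth and quasi-projective over $X$, and it maps to $X'$. Since $X''\to X''\times_XX'$ is a closed immersion, $X''$ is quasi-projective over $X'$, and hence basic.
\end{proof}

Over a Dedekind base, a flat separated group scheme of finite type with affine generic fibre is affine; this is a theorem of Raynaud, see \cite[Proposition 2.3.1]{An}. The following is a version for bases of any dimension.

\begin{corollary}\label{cor:groups}
Let $T$ be an integral scheme of finite type over $\Lambda$, and let $H\to T$ be a flat, separated group algebraic space of finite type with affine generic fibre. There is a blow-up $T'\to T$ along a nonzero ideal such that $H_{T'}$ is a closed subgroup scheme of $\GL(E)$, for some vector bundle $E$ on $T'$.
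\end{corollary}

\begin{proof}
The stack $BH$ is reduced, has separated diagonal, and has an affine generic stabilizer. It is flat over $T$, and its coherent ideals are pulled back from $T$. So Theorem \ref{thm:chow} gives a blow-up $T'$ such that $BH_{T'}$ carries a vector bundle with quasi-affine frame bundle $W$. Let $E$ be the underlying bundle on $T'$. Locally on $T'$, a frame of $E$ defines a section of $W\to T'$, and $H_{T'}\to\GL(E)$ identifies $H_{T'}$ with the stabilizer of this section. That stabilizer is closed because $W$ is separated.
\end{proof}

We end by returning to the stacks mentioned in the Introduction.

\begin{example}[Bundles of tori]
Glue the fibres of $\Gm^2\times\PP^1$ over $0$ and $\infty$ by the automorphism $(a,b)\mapsto(a,ab)$. The result is a torus $H$ over a nodal curve, the algebraic counterpart of \cite[Example 2.10]{Tr}. The weights of a representation of $H$ form a finite set stable under the monodromy, so the second factor acts trivially. Thus $BH$ is not basic. Blowing up the node opens the loop and splits the torus.
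\end{example}

\begin{example}[Finite covers do not suffice]
Let $T$ be a normal surface with a class $\alpha\in H^2(T,\Gm)$ of infinite order, and let $X$ be the associated gerbe \cite[Example 3.12]{EHKV}. Suppose that a basic stack $X_1$ were finite and surjective over $X$. We may take $X_1$ integral. It is the spectrum of a coherent algebra on $X$, graded by the action of the inertia. Homogeneous sections of nonzero degree are nilpotent, hence zero. So $X_1=X\times_TT_1$ for a finite surjection $T_1\to T$. By \cite[Theorem 3.6]{EHKV}, the pullback of $\alpha$ to $T_1$ comes from an Azumaya algebra, so it is torsion. Taking norms, we find that $\alpha$ is torsion, a contradiction. Hence ``projective'' cannot be improved to ``finite'' in Corollary \ref{cor:envelope}(ii), in contrast with the case of finite stabilizers.
\end{example}

\begin{example}[Prestable curves]
The stack $\mathfrak M_0^{\le m}$ of prestable curves of genus zero with at most $m$ nodes is smooth and has separated diagonal. For $m\ge2$ it is not a quotient stack \cite[Proposition 5.2]{Kr13}, and its diagonal is not quasi-affine \cite[\S2.1]{AHL}. The smooth curves form the basic open substack $B\mathrm{PGL}_2$. By Theorem \ref{thm:main}, a blow-up with centre in the locus of singular curves makes $\mathfrak M_0^{\le m}$ basic, already over $\mathbb Z$.
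\end{example}

\begin{problem}
Our blow-up depends on the choice of a chart, and we do not know whether there is a canonical one. Nor do we treat stacks with non-affine stabilizers. They have no basic modification, but one may ask whether, when the diagonal is separated, they are covered by a basic stack through a proper representable morphism. Olsson's theorem \cite{Ol} gives this for separated stacks, and Corollary \ref{cor:envelope} gives it when the stabilizers are affine.
\end{problem}

\end{document}
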